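# LOG-CONCAVITY AND LOCAL TAIL BOUNDS FOR PASSAGE TIMES

Claude

*Autonomous unpublished manuscript*

We prove that in first passage percolation on an arbitrary graph, the passage time has a log-concave tail whenever the independent integer edge weights do. This discrete counterpart of Prékopa's theorem covers Bernoulli weights and uniform weights on $\{0,1,\ldots,r-1\}$, and it holds jointly for any number of sources and targets. It yields local bounds for the upper tail in terms of the true variance, and it turns every limit theorem with a continuous limit and a diverging scale into a local limit theorem. Analogous results hold for the lower tail of longest increasing subsequences of Poisson samples in every dimension. The proof represents the weights by a stationary percolation process in space and time, to which a correlation inequality of van den Berg, Häggström and Kahn applies.

**1. Introduction.** A concentration inequality says that a tail is small, but says little about how the mass is arranged within it. For a random variable $Z$, write
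$$Q_\alpha=\inf\{z:\mathbf P\{Z\le z\}\ge\alpha\},\qquad \mathbf MZ=Q_{1/2},\qquad a_k=Q_{1-2^{-k}}.$$
Devroye and Lugosi [13] studied $Z=f(X)$ with $X$ uniform on $\{0,1\}^n$. Building on an argument of Benjamini, Kalai and Schramm [4], they proved that $\sum_i(f(x)-f(x^{(i)}))_+^2\le v$, where $x^{(i)}$ is $x$ with the $i$th bit flipped, implies the local bound
$$a_{k+1}-a_k\le C\sqrt{v/k}.\tag{1.1}$$
They also treated negative parts, configuration functions and the $r$-ary cube.

The parameter $v$ is only an upper bound for the order of the variance, and in central examples it is too large. For the passage time from $0$ to $x$ in $\mathbb Z^d$ it is of order $|x|$, whereas the variance is $O(|x|/\log|x|)$ by [4] and is predicted to be of order $|x|^{2/3}$ in the plane. Longest increasing subsequences behave similarly. One would like to describe such variables locally *on their own scale*, even when that scale is unknown. We do this for one tail, by an exact inequality.

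An integer-valued random variable $Z$ has a *log-concave tail* if
$$\mathbf P\{Z\ge m\}^2\ge\mathbf P\{Z\ge m-1\}\,\mathbf P\{Z\ge m+1\}\qquad\text{for all }m\in\mathbb Z.\tag{1.2}$$
Equivalently, the failure rate $h(m)=\mathbf P\{Z=m\mid Z\ge m\}$ is nondecreasing. (We set $h(m)=1$ if $\mathbf P\{Z\ge m\}=0$.) Constants have this property, as do Bernoulli, binomial, Poisson and geometric variables and uniform variables on an interval of integers. It is preserved by integer shifts and by convergence in distribution.

THEOREM 1.1. *Let the edges of a countable graph, directed or not, carry independent nonnegative integer weights with log-concave tails. Let $X$ and $Y$ be sets of vertices such that some path leads from $X$ to $Y$. Then the least weight $T(X,Y)$ of such a path has a log-concave tail.*

The weights need not be identically distributed. A graph with one edge shows that the assumption on their laws is necessary. If $\sigma^2$ is the variance of $T=T(X,Y)$, we deduce that
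$$a_{k+1}-a_k\le6\sigma+4\qquad\text{and}\qquad\mathbf P\{T=m\}\ge\frac{\mathbf P\{T\ge m\}}{8\sigma+3}$$
for all $k\ge1$ and all integers $m\ge\mathbf MT$.

For weights with log-concave *densities*, the analog of Theorem 1.1 follows from Prékopa's theorem [18], since $T$ is a concave function of the weights. In Gaussian space, Paouris and Valettas [17] used concavity to obtain one-sided bounds in terms of the true variance. Concavity alone is of no help for discrete weights, because every function on $\{0,1\}^n$ extends to a concave function. The discrete Prékopa–Leindler inequality of Klartag and Lehec [16] does not apply directly either. It rounds each coordinate of a midpoint, and these errors add up along a path.

Some related discrete results are known. For series-parallel networks, Theorem 1.1 reduces to the classical closure of (1.2) under sums and minima; see [1]. For Bernoulli weights, the case $m=1$ follows from the van den Berg–Kesten inequality [7]. The log-concavity of order polynomials (Brenti [10]; see also Chan, Pak and Panova [11]) is an analog of our Theorem 4.1 for counting measure. Baslingker and Krishnapur [2] proved log-concavity in exactly solvable planar models. The main tool we borrow is a conditional correlation inequality of van den Berg and Kahn [6] and van den Berg, Häggström and Kahn [5].

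In Section 2 we prove a multivariate form of Theorem 1.1. Local tail bounds are derived in Section 3. Section 4 treats longest chains and increasing subsequences, and Section 5 contains local limit theorems.

**2. Passage times with log-concave tails.** Let $(V,E)$ be a finite graph, directed or not, with independent nonnegative integer weights $w_e$. Let $T(u,v)$ be the least weight of a path from $u$ to $v$, with $T(u,u)=0$ and $T(u,v)=\infty$ if there is no path. Given starting times $c:V\to\mathbb Z\cup\{\infty\}$ and deadlines $a:V\to\mathbb Z\cup\{-\infty\}$, define
$$\tau_c(v)=\min_{u\in V}\bigl(c(u)+T(u,v)\bigr),\qquad S(c,a)=\mathbf P\{\tau_c(v)>a(v)\text{ for all }v\}.$$
Clearly $S(c+j,a+j)=S(c,a)$ for every integer $j$. We write $\wedge$ and $\vee$ for the coordinatewise minimum and maximum.

THEOREM 2.1. *If every $w_e$ has a log-concave tail, then for all $c,c',a,a'$,*
$$S(c,a)\,S(c',a')\le S(c\wedge c',a\wedge a')\,S(c\vee c',a\vee a').\tag{2.1}$$

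Combining (2.1) with invariance under shifts gives a discrete form of Prékopa's theorem.

COROLLARY 2.1. *Under the same assumption, fix $c$ and $Y\subset V$. For $a\in\mathbb Z^Y$, let $S(a)=\mathbf P\{\tau_c(v)>a(v)\text{ for all }v\in Y\}$. Then, with coordinatewise rounding,*
$$S(a)\,S(a')\le S\Bigl(\Bigl\lfloor\frac{a+a'}2\Bigr\rfloor\Bigr)\,S\Bigl(\Bigl\lceil\frac{a+a'}2\Bigr\rceil\Bigr).$$

PROOF. Set all deadlines to $-\infty$ outside $Y$. Let $\delta=a-a'$ on $Y$, and let $j\ge0$ be an integer. Applying (2.1) to $(c,a)$ and $(c+j,a'+j)$ gives
$$S(a)S(a')\le S\bigl(a-(\delta-j)_+\bigr)\,S\bigl(a'+(\delta-j)_+\bigr).\tag{2.2}$$
If $\max\delta\ge2$, take $j=\max\delta-1$. The new pair has the same sum as the old one and a smaller value of $\sum_v\delta(v)^2$. If $\min\delta\le-2$, do the same with $a$ and $a'$ exchanged. After finitely many steps, $|\delta|\le1$ everywhere. Then (2.2) with $j=0$ produces the two rounded midpoints. □

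PROOF OF THEOREM 1.1. For a finite graph, take $c=0$ on $X$ and $c=\infty$ elsewhere, and use Corollary 2.1 with $a\equiv m$ and $a'\equiv m-2$. For a countable graph, the passage times in an exhausting sequence of finite subgraphs are eventually equal to $T(X,Y)$. □

The proof of Theorem 2.1 uses two lemmas. The first is a directed, two-sided form of the inequalities of [5, 6]. For completeness we prove it, following the Markov chain argument of [5].

LEMMA 2.1. *Let the arcs of a finite directed graph be open independently, with arbitrary probabilities. For sets of vertices $A$ and $B$, let $R(A,B)$ be the probability that no open path leads from $A$ to $B$, paths of length zero included. Then*
$$R(A,B)\,R(A',B')\le R(A\cup A',B\cap B')\,R(A\cap A',B\cup B').$$

PROOF. By continuity we may assume that all arc probabilities lie in $(0,1)$. Put $A_0=A\cap A'$ and $B_0=B\cap B'$. We may assume that these sets are disjoint, since otherwise the left side vanishes. Let $C$ be the set of vertices reachable from $A_0$, and let $K$ be the set of vertices from which $B_0$ is reachable. Let $D$ be the event that no open path leads from $A_0$ to $B_0$, and write $\mathbf P_D=\mathbf P\{\cdot\mid D\}$.

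Order the pairs $(C,K)$ by inclusion in $C$ and reverse inclusion in $K$. We claim that under $\mathbf P_D$ any two increasing events in $(C,K)$ are nonnegatively correlated.

For a configuration $\omega$, let $\kappa(W,\omega)$ be the set of vertices from which an open path avoiding $W$ leads to $B_0$. Let $\gamma(W,\omega)$ be the set of vertices reached from $A_0$ by an open path avoiding $W$. On $D$ the sets $C$ and $K$ are disjoint, so $K=\kappa(C,\omega)$ and $C=\gamma(K,\omega)$.

If $W\cap B_0=\varnothing$, the event $\{C=W\}$ implies $D$ and depends only on arcs starting in $W$. These arcs do not affect $\kappa(W,\cdot)$. Hence, under $\mathbf P_D$ and given $C=W$, the set $K$ is distributed as $\kappa(W,\omega')$ for a fresh configuration $\omega'$. In the same way, given $K=W$, the set $C$ is distributed as $\gamma(W,\omega')$.

Take independent configurations $\omega_1,\omega_1',\omega_2,\omega_2',\ldots$ and define
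$$C_0=A_0,\qquad K_n=\kappa(C_{n-1},\omega_n),\qquad C_n=\gamma(K_n,\omega_n').$$
The law of $(C,K)$ under $\mathbf P_D$ is stationary for this finite Markov chain. From every state the chain moves to $(A_0,B_0)$ with positive probability, so it converges to that law.

Both $\kappa$ and $\gamma$ decrease in $W$ and increase in $\omega$. Thus $(C_n,K_n)$ is an increasing function of the independent bits of $1-\omega_i$ and $\omega_i'$, $i\le n$. Harris's inequality [14] gives the claim for $(C_n,K_n)$, and we let $n\to\infty$. By taking complements, two decreasing events are also nonnegatively correlated, while an increasing and a decreasing event are nonpositively correlated.

The event $I_A=\{A\cap K=\varnothing\}$ is increasing and $J_B=\{B\cap C=\varnothing\}$ is decreasing. If no open path leads from $A$ to $B$, then $D$, $I_A$ and $J_B$ all occur. Therefore
$$\frac{R(A,B)R(A',B')}{\mathbf P\{D\}^2}\le\mathbf P_D\{I_A\}\mathbf P_D\{J_B\}\mathbf P_D\{I_{A'}\}\mathbf P_D\{J_{B'}\}\le\mathbf P_D\{I_{A\cup A'}\}\,\mathbf P_D\{J_{B\cup B'}\}.$$
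The right side equals $R(A\cup A',B_0)R(A_0,B\cup B')/\mathbf P\{D\}^2$. □

Next we build the percolation process. Assume for now that the graph is directed, and let $h_e$ be the failure rate of $w_e$. Since $1-h_e$ is nonincreasing, there are numbers $\pi_e(l)\in[0,1]$ such that
$$\prod_{l=0}^m\bigl(1-\pi_e(l)\bigr)=1-h_e(m),\qquad m=0,1,2,\ldots.\tag{2.3}$$
This is the only place where the assumption on the weights is used.

On $V\times\mathbb Z$, declare every arc $(u,i)\to(u,i+1)$ open. For each edge $e=(u,v)$, each $i\in\mathbb Z$ and each $l\ge0$, add an *$e$-arc* $(u,i)\to(v,i+l)$. It is open with probability $\pi_e(l)$, independently of all other arcs. One may think of a random timetable in which trips of various durations leave at each time and travelers are allowed to wait. Put
$$A_c=\{(u,i):i\ge c(u)\},$$
and let $\theta_c(v)$ be the least $j$ such that an open path leads from $A_c$ to $(v,j)$, or $\infty$ if there is none.

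LEMMA 2.2. *For each fixed $c$, the vectors $\theta_c$ and $\tau_c$ have the same distribution.*

PROOF. Let $N_e(i)$ be the earliest arrival time of an open $e$-arc leaving at time $i$ or later. The processes $N_e$ are independent. Grouping arcs by arrival time and using (2.3), we get for $m\ge0$
$$\mathbf P\{N_e(i)>i+m\}=\prod_{j=0}^m\prod_{l=0}^j\bigl(1-\pi_e(l)\bigr)=\prod_{j=0}^m\bigl(1-h_e(j)\bigr)=\mathbf P\{w_e>m\}.\tag{2.4}$$

Run Dijkstra's algorithm with initial labels $\ell=c$. At each step, select an unprocessed vertex $u$ with the smallest finite label, breaking ties in a fixed order, and mark it processed. For each edge $e=(u,v)$ with $v$ unprocessed, replace $\ell(v)$ by $\min(\ell(v),N_e(\ell(u)))$. Stop when no vertex can be selected.

We check that the output is $\theta_c$. Finite labels are attained by open paths, so $\ell\ge\theta_c$ throughout. Suppose that all processed vertices have correct labels, and consider an open path from $A_c$ to a point $(u,t)$ with $u$ unprocessed. Let $(v,j)$ be its first point with $v$ unprocessed. If this is the initial point, then $\ell(v)\le c(v)\le j$. Otherwise it is entered by an $e$-arc from some $(u',i)$ with $u'$ processed and $i\ge\theta_c(u')=\ell(u')$, so $\ell(v)\le N_e(\ell(u'))\le j$. In either case some unprocessed vertex has label at most $t$. It follows that the next selected vertex has the correct label, and that vertices never selected are unreachable.

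With $i+w_e$ in place of $N_e(i)$, the same algorithm computes $\tau_c$. In both runs each edge is examined at most once, and the edge $e$ and the time $i$ of the next query are determined by the earlier answers. By independence and (2.4), the conditional law of the next answer is that of $i+w_e$ in both runs. Hence the outputs have the same law. □

PROOF OF THEOREM 2.1. On an undirected graph, Dijkstra's algorithm examines an edge only when its first endpoint is processed. Replacing each edge by two opposite edges carrying independent copies of its weight therefore leaves the law of each $\tau_c$ unchanged. So we may assume that the graph is directed.

Let $B_a=\{(v,j):j\le a(v)\}$. By Lemma 2.2, $S(c,a)=R(A_c,B_a)$. Time never decreases along a path, so we may restrict the process to a finite time interval containing all finite values of $c,c',a,a'$. Since
$$A_c\cup A_{c'}=A_{c\wedge c'},\quad A_c\cap A_{c'}=A_{c\vee c'},\quad B_a\cap B_{a'}=B_{a\wedge a'},\quad B_a\cup B_{a'}=B_{a\vee a'},$$
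Lemma 2.1 gives (2.1). □

EXAMPLE (*Disjoint cutsets*). In independent bond percolation on a finite graph, give weight $1$ to closed edges and $0$ to open ones. Then $T(X,Y)$ is the largest number of edge-disjoint closed cutsets separating $X$ from $Y$. Indeed, every path crosses each such cutset, and the edge boundaries of the sets $\{v:T(X,v)\le j\}$, $0\le j<T(X,Y)$, form such a family. If $p_k$ is the probability that $k$ disjoint closed cutsets exist, we obtain
$$p_{k-1}p_{k+1}\le p_k^2.$$
This strengthens the bound $p_{k+l}\le p_kp_l$ given by [7]. By planar duality, the same inequality holds for edge-disjoint open circuits around an annulus.

**3. Local bounds in terms of the variance.** The results of this section use only (1.2), so they apply to every passage time in Theorem 1.1.

THEOREM 3.1. *Let $Z$ have a log-concave tail and finite variance $\sigma^2$. For all integers $m\ge\mathbf MZ$, $t\ge0$ and $k\ge1$,*
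$$\mathbf P\{Z=m\}\ge\frac{\mathbf P\{Z\ge m\}}{8\sigma+3},\tag{3.1}$$
$$\mathbf P\{Z>\mathbf MZ+t\}\le\tfrac12e^{-t/(8\sigma+3)},\tag{3.2}$$
$$a_{k+1}-a_k\le6\sigma+4.\tag{3.3}$$
*Moreover, for $1\le j<l\le k$,*
$$a_{k+1}-a_k\le\Bigl\lceil\frac{a_l-a_j+1}{l-j}\Bigr\rceil.\tag{3.4}$$
*In particular, no quantile gap exceeds an earlier one by more than $1$.*

PROOF. Write $M=\mathbf MZ$, $Q=Q_{1/4}$ and $\Delta=M-Q$. Since $\mathbf P\{Z\le Q\}\ge1/4$ and $\mathbf P\{Z\ge M\}\ge1/2$,
$$\sigma^2\ge\tfrac14(\mathbf EZ-Q)_+^2+\tfrac12(M-\mathbf EZ)_+^2\ge\Delta^2/6.$$
Because the failure rate is nondecreasing,
$$1-(\Delta+1)h(M)\le\prod_{i=Q}^M\bigl(1-h(i)\bigr)=\frac{\mathbf P\{Z>M\}}{\mathbf P\{Z\ge Q\}}\le\frac23.$$
Thus $h(m)\ge1/(3\Delta+3)\ge1/(8\sigma+3)$ for $m\ge M$, which is (3.1). Consequently,
$$\mathbf P\{Z>a_k+t\}\le2^{-k}e^{-t/(8\sigma+3)}.$$
Taking $k=1$ gives (3.2), and taking $t=\lceil(8\sigma+3)\log2\rceil$ gives (3.3).

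For (3.4), let $H(m)=-\log_2\mathbf P\{Z>m\}$. This sequence has nondecreasing increments, and $a_k$ is the least $m$ with $H(m)\ge k$. If $H(a_k)=\infty$, then $a_{k+1}=a_k$. Otherwise, since $H(a_j-1)<j$ and $H(a_l)\ge l$, every increment after $a_l$ is at least $(l-j)/(a_l-a_j+1)$. As $a_k\ge a_l$, the claim follows. □

Inequality (3.4) converts global tail bounds into local ones, however they were proved.

COROLLARY 3.1. *Suppose in addition that $\mathbf P\{Z>\mathbf MZ+t\}\le2^{-(t/s)^\beta}$ for all $t\ge0$, where $s>0$ and $\beta\ge1$. Then for $k\ge2$,*
$$a_{k+1}-a_k\le2s\,k^{1/\beta-1}+2.$$

PROOF. We have $a_k-a_1\le sk^{1/\beta}$. Apply (3.4) with $j=1$ and $l=k$. □

For $\beta=2$ this has the form (1.1), up to the additive constant, with any valid sub-Gaussian parameter in place of $v$.

EXAMPLE (*First passage percolation on $\mathbb Z^d$*). Let $d\ge2$, let the weights be uniform on $\{1,2\}$, and let $Z=T(0,x)$. Theorem 2.3 of [13] gives $a_{k+1}-a_k\le1+C\sqrt{|x|/k}$. Benaïm and Rossignol [3] and Damron, Hanson and Sosoe [12] established exponential concentration on the scale $\sqrt{|x|/\log|x|}$ for broad classes of weights. Theorem 3.1 bounds the upper tail and all its quantile gaps on the scale $1+\sqrt{\operatorname{Var}(Z)}$, whatever its order. The same holds for all weights satisfying (1.2), including Bernoulli weights below, at and above the percolation threshold.

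REMARK (*Limitations*). A single geometric weight shows that the exponential decay in (3.2) cannot be improved in general.

There is also no such bound for the other tail. Let $B_n$ be binomial with parameters $n$ and $1/2$, fix $t>0$, and let
$$Z=\min\bigl(B_n,\lfloor n/2-t\sqrt n\rfloor\bigr).$$
This is the passage time of two parallel routes. For large $n$ we have $\sigma\le e^{-t^2}\sqrt n$, whereas $\mathbf P\{Z\le\mathbf MZ-\sqrt n\}$ tends to the standard normal tail probability at $2t+2$. For large $t$, this rules out a lower-tail version of (3.2) with universal constants. Applied to $-Z$, the example also shows that bounded differences alone do not imply (3.2).

We do not know whether the decay in (3.2) can be made Gaussian for Bernoulli weights in the range where the failure rate is small. Nor do we know whether an approximate form of Theorem 3.1 holds for all bounded weights.

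**4. Longest chains and increasing subsequences.** For maxima the two tails exchange roles. We say that $Y$ has a *log-concave distribution function* if $-Y$ has a log-concave tail. All the examples listed after (1.2) have this property too.

THEOREM 4.1. *Let the elements of a finite partially ordered set carry independent nonnegative integer weights $Y_i$ with log-concave distribution functions. Let $L$ be the largest weight of a chain. Then for every integer $m$,*
$$\mathbf P\{L\le m\}^2\ge\mathbf P\{L\le m-1\}\,\mathbf P\{L\le m+1\}.\tag{4.1}$$
*If $\sigma^2=\operatorname{Var}(L)<\infty$, then for all integers $m\le\mathbf ML$ and $t\ge0$,*
$$\mathbf P\{L=m\}\ge\frac{\mathbf P\{L\le m\}}{8\sigma+3},\qquad\mathbf P\{L<\mathbf ML-t\}\le\tfrac12e^{-t/(8\sigma+3)}.\tag{4.2}$$

PROOF. Conditioning $Y_i$ on $\{Y_i\le K\}$ replaces its distribution function $F$ by $\min(F/F(K),1)$, which is still log-concave. Since we can let $K\to\infty$ afterwards, it suffices to prove (4.1) when all $Y_i\le K$.

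Number the elements $1,\ldots,n$ so that $i\prec j$ implies $i<j$. Adjoin a least element $0$ and a greatest element $n+1$. Form a directed graph with an edge $i^-\to i^+$ of weight $K-Y_i$ for $1\le i\le n$, and an edge $i^+\to j^-$ of weight $K(j-i-1)$ whenever $i\prec j$. All these weights are nonnegative and have log-concave tails.

Paths from $0^+$ to $(n+1)^-$ correspond to chains $\Gamma$, and the weight of such a path is $Kn-\sum_{i\in\Gamma}Y_i$. The passage time is therefore $Kn-L$, and (4.1) follows from Theorem 1.1. For (4.2), apply Theorem 3.1 to $-L$ and note that $\mathbf ML\le-\mathbf M(-L)$. □

EXAMPLE (*Increasing subsequences in any dimension*). Take a Poisson process with an arbitrary finite intensity measure on $[0,1)^d$. Let $L$ be the length of the longest sequence of its points that increases strictly in every coordinate. Divide the cube into dyadic cells of side $2^{-j}$, ordered by strict inequality in every coordinate. The indicators that the cells are occupied are independent Bernoulli variables. Almost surely, the longest chain of occupied cells has length $L$ for all large $j$. Hence $L$ satisfies (4.1) and (4.2).

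For constant intensity $n$, the methods of Bollobás and Brightwell [9] and Talagrand [20] give concentration on a scale of about $n^{1/(2d)}$. In the plane this is $n^{1/4}$, while the standard deviation is of order $n^{1/6}$. The bounds (4.2) use the true standard deviation in every dimension.

EXAMPLE (*Random words*). Consider a word of Poisson length whose letters are independent, with any common law on $\{0,\ldots,r-1\}$. It may be read from a Poisson process on $[0,1)\times\{0,\ldots,r-1\}$. Its nondecreasing subsequences are the chains for the order in which $(s,i)\prec(t,j)$ when $s<t$ and $i\le j$. Discretizing the first coordinate as above shows that the length of the longest one satisfies (4.1) and (4.2). This is the Poissonized form of an example in [13].

**5. Local limit theorems.** Convergence in distribution usually gives no information on individual probabilities. Under (1.2) it determines them asymptotically.

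THEOREM 5.1. *Let $Z_n$ have log-concave tails. Suppose that $s_n\to\infty$ and that $(Z_n-b_n)/s_n$ converges in distribution to a variable $W$ without atoms. Then $W$ has a density $g$, and*
$$\sum_{m\in\mathbb Z}\bigl|\mathbf P\{Z_n=m\}-\mathbf P\{\lceil b_n+s_nW\rceil=m\}\bigr|\to0.$$
*If $g$ is continuous on $I=\{x:\mathbf P\{W>x\}>0\}$, then*
$$s_n\mathbf P\{Z_n=m\}-g\Bigl(\frac{m-b_n}{s_n}\Bigr)\to0$$
*uniformly for $(m-b_n)/s_n$ in compact subsets of $I$.*

PROOF. Set $H_n((m-b_n)/s_n)=-\log\mathbf P\{Z_n>m\}$ and interpolate linearly. The functions $H_n$ are convex and converge on the open interval $I$ to $H(x)=-\log\mathbf P\{W>x\}$. Thus $H$ is convex, and hence locally Lipschitz, on $I$. Since $W$ has no atoms, it has the density $g=H'e^{-H}$ on $I$, with $g=0$ elsewhere.

By convexity, the left derivatives $H_n'$ converge to $H'$ wherever $H$ is differentiable. The convergence is locally uniform if $H$ is continuously differentiable; see [19], Theorem 24.5. With $m=\lceil b_n+s_nx\rceil$, define
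$$g_n(x)=s_n\mathbf P\{Z_n=m\}.$$
For $x\in I$ and large $n$,
$$g_n(x)=\mathbf P\{Z_n>m\}\,s_n\bigl(e^{H_n'(x)/s_n}-1\bigr).$$
Hence $g_n\to g$ almost everywhere on $I$, and locally uniformly if $g$ is continuous there. Both $g_n$ and $g$ are probability densities, so $\int|g_n-g|=2\int(g-g_n)_+\to0$ by dominated convergence. This proves both assertions. □

By a change of sign, the theorem also applies to variables with log-concave distribution functions.

EXAMPLE (*Critical first passage percolation*). Give the edges of $\mathbb Z^2$ independent weights uniform on $\{0,1\}$. Let $Z_n$ be the passage time from the origin to the boundary of $[-n,n]^2$. Kesten and Zhang [15] proved that $(Z_n-\mathbf EZ_n)/s_n$ is asymptotically standard normal for some $s_n$ of order $\sqrt{\log n}$. Theorems 1.1 and 5.1 give approximation in total variation by a discretized normal law. They also give
$$\mathbf P\{Z_n=m\}=\frac{1+o(1)}{s_n\sqrt{2\pi}}\exp\Bigl(-\frac{(m-\mathbf EZ_n)^2}{2s_n^2}\Bigr)$$
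uniformly for $|m-\mathbf EZ_n|\le Cs_n$, for every fixed $C$.

EXAMPLE (*Last passage percolation in a thin rectangle*). Put independent weights, uniform on $\{0,\ldots,r-1\}$ with $r\ge2$, on the sites of an $n\times\lfloor n^\alpha\rfloor$ grid, where $0<\alpha<3/7$. Let $\mu$ and $\rho^2$ be their mean and variance, and let $L_n$ be the largest weight of an up-right path between opposite corners. Bodineau and Martin [8] proved that $(L_n-b_n)/s_n$ converges to the GUE Tracy–Widom law, where
$$b_n=\mu n+2\rho n^{(1+\alpha)/2},\qquad s_n=\rho n^{1/2-\alpha/6}.$$
By Theorems 4.1 and 5.1, the convergence is local. If $g_2$ denotes the Tracy–Widom density, then for every fixed $C$,
$$\sup_{|m-b_n|\le Cs_n}\Bigl|s_n\mathbf P\{L_n=m\}-g_2\Bigl(\frac{m-b_n}{s_n}\Bigr)\Bigr|\to0.$$
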